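# Generic closed surfaces in ℝ³ are rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generic case of Euler's rigidity conjecture for smooth surfaces. For every closed orientable surface, an open dense set of smooth immersions into ℝ³ are infinitesimally rigid, are determined by their metric among nearby immersions, and admit no bending. There is no assumption on genus or curvature.

## 1. Introduction

Let Σ be a closed, connected, oriented surface, and let $\mathrm{Imm}^k$ be the space of $C^k$ immersions $f:\Sigma\to\mathbb R^3$. Write $g_f$ for the induced metric. Call $f$ *flexible* if it is the initial point of a continuous path in $\mathrm{Imm}^3$ of immersions that all induce $g_f$ and are not all congruent. An *infinitesimal bending* of $f$ is a map $V:\Sigma\to\mathbb R^3$ whose strain
$$e_f(V)_{ij}=\tfrac12(f_i\cdot V_j+f_j\cdot V_i)$$
vanishes. It is *trivial* if $V=a\times f+b$ for constant vectors $a,b$.

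The rigidity conjecture, which goes back to Euler, asserts that no smooth closed surface is flexible. See [Gl] and [Sp, Ch. 12].

### Previous results

* **Polyhedra.** Connelly [Co] constructed a flexible polyhedron. Generic triangulated surfaces are nevertheless rigid, by Gluck [Gl] for spheres and Fogelsanger [Fo] for every genus. These proofs are finite-dimensional and algebraic.
* **Convex and tight surfaces.** Convex surfaces are determined by their metric (Cohn-Vossen, Herglotz, Pogorelov; see [Sp]). So are tight surfaces that are analytic (Alexandrov [Al]), or that satisfy conditions on their parabolic curves and closed asymptotic curves (Nirenberg [Ni], Han–Khuri [HK]).
* **Counterexamples to stronger statements.** Smooth closed surfaces can have nontrivial infinitesimal bendings, and can have arbitrarily close noncongruent isometric copies [ST]. Ghomi, Qiu, Raffaelli and Zhang [GQRZ] recently found such examples among tight surfaces. They note that no smooth flexible closed surface is known.

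The preprint [An] announced the conjecture for all embedded surfaces. Its argument rests on the assertion that every surface without a planar open subset is infinitesimally rigid, which the examples of [GQRZ] contradict.

To my knowledge, it was not known for any genus whether inflexible, or infinitesimally rigid, smooth surfaces are dense. The difficulty is that the linearized equation has mixed type when the curvature changes sign.

### New results

**Theorem A.** *There is an open dense set $\mathcal R\subset\mathrm{Imm}^\infty$ such that each $f\in\mathcal R$ has an open neighbourhood $\mathcal O_f\subset \mathrm{Imm}^3$ and a constant $C$ with the following properties.*

1. *Every $H^1$ infinitesimal bending of $f$ is trivial. So is every $C^3$ infinitesimal bending of any member of $\mathcal O_f$.*
2. *For $f_1,f_2\in\mathcal O_f$ there is a rigid motion $\rho$ with*
$$\|f_1-\rho\circ f_2\|_{H^1}\le C\|g_{f_1}-g_{f_2}\|_{H^2}.$$
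*In particular, members of $\mathcal O_f$ with the same metric are congruent.*
3. *No member of $\mathcal O_f$ is flexible.*

*Consequently, for every $3\le k\le\infty$, the flexible immersions are nowhere dense in $\mathrm{Imm}^k$.*

Embeddings form an open set, so the same holds for closed embedded surfaces. By the examples above, conclusions 1 and 2 fail without genericity. The theorem does not decide whether an exceptional flexible surface exists.

We also prove a density theorem for the flow $X_f$ of asymptotic lines, defined in §2. The structural stability of asymptotic lines was studied in [GGS].

**Theorem B.** *The immersions for which $X_f$ is Morse–Smale are dense in $\mathrm{Imm}^\infty$.*

Here *Morse–Smale* means three things: there are finitely many zeros and closed orbits, all hyperbolic; every limit set is one of these; and there are no saddle connections.

### Method

The starting point is an idea of An and Huang [AH], developed for static vacuum extensions. If a kernel element persists as a hypersurface is moved, a Green identity forces a quadratic expression in the variation of the second fundamental form to vanish. In §6 we apply this to infinitesimal bendings.

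The idea requires compactness, which in [AH] comes from ellipticity. We obtain it from Theorem B. Giroux's convexity theorem in contact topology [Gi] supplies an escape function, and hence a positive commutator estimate (§5). Escape functions are used similarly for internal waves [CS, CdV].

The proof of Theorem B follows Peixoto's strategy [Pe, PM]. His theorem does not apply directly, because we may only perturb $f$, and doing so changes both families of asymptotic lines. Section 3 constructs suitable perturbations. The last step (§7) is the classical correspondence between isometric pairs and infinitesimal bendings [CV].

## 2. The flow of asymptotic lines

In §§2–4 all immersions are smooth. Let $\nu,A,K$ be the unit normal, second fundamental form and Gauss curvature.

For a symmetric 2-tensor $B$, define $\hat B(\xi,\xi)=B(\xi^\perp,\xi^\perp)$, where $\xi^\perp$ is the vector dual to the covector $\xi$, rotated by $\pi/2$. Then
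$$\hat B^{ij}B_{ij}=2\det B,\qquad \hat B^{ij}A_{ij}=\hat A^{ij}B_{ij},$$
and the Codazzi equation for $B$ reads $\operatorname{div}\hat B=0$.

Fix an auxiliary norm $|\xi|$ and put
$$p=\hat A(\xi,\xi),\qquad H_p=p_\xi\cdot\partial_x-p_x\cdot\partial_\xi,\qquad N_f=\{p=0\}\subset S^*\Sigma .$$
The field $|\xi|^{-1}H_p$ descends to $S^*\Sigma=(T^*\Sigma\setminus0)/\mathbb R_+$. Let $X_f$ be its restriction to $N_f$.

Where the surface is a graph $z=u(x,y)$, use coordinates $(x,y,w)$ on $S^*\Sigma$ with $\xi=\pm(dy-w\,dx)$. Then $N_f=\{F=0\}$, and $X_f$ is a nonvanishing function times $Y$, where
$$F=u_{xx}+2wu_{xy}+w^2u_{yy},\qquad Y=F_w(\partial_x+w\partial_y)-(F_x+wF_y)\partial_w .$$
We have $\iota_Y(dx\wedge dy\wedge dw)=(dy-w\,dx)\wedge dF$. Thus, when $N_f$ is a regular level set, $X_f$ directs its characteristic foliation in the contact manifold $S^*\Sigma$.

Consider the following condition.

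**(G)** $A$ vanishes nowhere, $N_f$ is a regular level set, and the zeros of $X_f$ are nondegenerate.

It is open, and it is dense by Thom's transversality theorem. Indeed, $A=0$ is three conditions on a surface, and $F=F_w=F_x=F_y=0$ is four independent conditions on a 3-manifold. Nondegeneracy says that $(F,F_w,F_x+wF_y)$ is transverse to $0$.

Condition (G) has the following consequences.

* $N_f$ is a closed oriented surface, possibly empty or disconnected. The antipodal map $\xi\mapsto-\xi$ preserves its orientation and reverses $X_f$.
* Over $\{K<0\}$, the surface $N_f$ is a four-sheeted cover, $X_f\neq0$, and orbits project to asymptotic lines.
* The zeros are hyperbolic, since the linearization of $Y|_{N_f}$ at a zero has trace $-F_y\ne0$.
* Every nonconstant orbit passes over $\{K<0\}$. Indeed, over $\{K=0\}$ we have $F_w=0\neq F_{ww}$, so $Y(F_w)\neq0$ unless $Y=0$.
* The set $\{K=0\}$ has empty interior. Otherwise $F=F_w=0$ on a graph $w=w(x,y)$, which forces $dF=0$ there.

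### Good points

Suppose that $K<0$ and $u_{yy}\ne0$. Put $\kappa=(u_{xy}^2-u_{xx}u_{yy})^{1/2}$, $\lambda=\log\kappa$, $\kappa_1=\kappa$ and $\kappa_2=-\kappa$. The asymptotic slopes are $w_i=(\kappa_i-u_{xy})/u_{yy}$, and $F_w=2\kappa_i$ at $w=w_i$. Define
$$D_i=\partial_x+w_i\partial_y,\qquad \beta_i=D_iw_i,\qquad \theta_i=\partial_yw_i+D_i\lambda,$$
$$\gamma_i=\theta_i^2+(\partial_yw_i)^2-\beta_i\,\partial_y\lambda-D_i^2\lambda .$$
The obstructions to the perturbations of §3 will be solutions $(\mu_1,\mu_2)$ of
$$D_i\mu_i+2(\partial_yw_i)\mu_i=0\quad(i=1,2),\tag{1}$$
$$E:=(\beta_1\partial_y\mu_1+\gamma_1\mu_1)-(\beta_2\partial_y\mu_2+\gamma_2\mu_2)=0.\tag{2}$$
We exclude them by a dimension count in the spirit of [Gr, §2.3.8].

**Lemma 1.** *In the space of 8-jets of such functions $u$ there is a closed semialgebraic set $Z$, of codimension at least 3, with the following property. Every smooth local solution of (1)–(2) vanishes wherever $j^8u\notin Z$.*

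*Proof.* By (1), a derivative of $\mu_i$ of order $r$ is a linear combination of the $\partial_y^j\mu_i$ with $j\le r$. The coefficients depend algebraically on $j^{r+2}u$. Hence the 15 expressions $\partial^\alpha E$, $|\alpha|\le4$, are smooth semialgebraic functions of $j^8u$ and of the 12 variables $\partial_y^j\mu_i$, $j\le5$.

Let $\ell_i=\xi_1+w_i\xi_2$. The linearization of $u\mapsto\lambda$ has symbol $-u_{yy}\ell_1\ell_2/(2\kappa^2)$. The highest derivatives of $u$ in $\partial^\alpha E$ have order $|\alpha|+4$ and come only from the terms $D_i^2\lambda$. They enter linearly, with symbol
$$\xi^\alpha\,\frac{u_{yy}}{2\kappa^2}\,\ell_1\ell_2\,(\mu_1\ell_1^2-\mu_2\ell_2^2).$$
If $(\mu_1,\mu_2)\ne0$, these polynomials are linearly independent, so the 15 equations have independent differentials.

Project their zero set in $\{(\mu_1,\mu_2)\neq0\}$ to the jet space. The image is semialgebraic, of codimension at least $15-12=3$. Let $Z$ be its closure, which has the same dimension. ∎

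Call a point of $\{K<0\}$ *good* if, in some Cartesian frame, the surface is locally a graph and satisfies $u_{yy}\neq0$, $\beta_1\beta_2\ne0$ and $j^8u\notin Z$ at that point. This condition is open jointly in $f$ and the point. A straight asymptotic arc contains no good point, since one $\beta_i$ vanishes on it.

**Lemma 2.** *For a dense set of $f$, condition (G) holds and every asymptotic arc in $\{K<0\}$ contains a good point. Moreover, the set*
$$\mathcal G=\{f:\ \text{(G) holds and every nonconstant orbit of }X_f\text{ passes over a good point}\}$$
*is open and dense.*

*Proof.* The expression $D_j^r\beta_i$ has order $r+3$ in $u$, with nonzero symbol $-\ell_j^r\ell_i^3/(2\kappa_i)$. Hence $\beta_i=D_j\beta_i=D_j^2\beta_i=0$ has codimension 3.

By Thom's theorem, a residual set of immersions avoids these conditions, and avoids $Z$, in each of a countable dense set of frames. For such immersions the zeros of $\beta_1\beta_2$ are isolated along asymptotic arcs. This proves the first assertion and the density of $\mathcal G$.

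For openness, choose small disjoint neighbourhoods of the hyperbolic zeros that contain no complete nonconstant orbit of any nearby field. Their complement is compact. Each of its points flows, in positive or negative time, to a point lying over a good point. This persists under perturbation. ∎

## 3. Pushing all asymptotic lines to the left

A coordinate $s$ on a transversal to $X_f$ *increases to the left* if $(X_f,\partial_s)$ is positively oriented. We always use such coordinates, so holonomy maps are increasing.

A *box* is a coordinate square $\{|\eta_1|,|\eta_2|\le d\}\subset\{K<0\}$ whose coordinate lines are asymptotic. It lifts to four flow boxes in $N_f$, each with transverse coordinate $s=\pm\eta_i$.

**Lemma 3.** *Assume (G). Every good point is the centre of arbitrarily small boxes with the following property. There is a smooth family $f_t$, with $f_0=f$ and $f_t=f$ outside the box, whose entry-to-exit maps $\phi_t:[-d,d]\to[-d,d]$ satisfy*
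$$\partial_t\phi_t(s)>0\qquad(|s|<d,\ |t|\text{ small})$$
*in all four flow boxes.*

*Proof.* Take a box all of whose points are good in one frame, with $D_i\eta_i=0$. Choose the sign of $\eta_i$ so that it increases to the left in the lift directed by $+D_i$. It suffices to treat these two lifts, since the maps in the antipodal lifts are $s\mapsto-\phi_t^{-1}(-s)$. Put $J=(-d,d)$.

*Step 1: the first variation.* Replace $u$ by $u+t\zeta$, where $\zeta$ is smooth and vanishes outside the box. With $v_i=(1,w_i)$, the slope $w_i$ has first variation $-\zeta_{ab}v_i^av_i^b/(2\kappa_i)$. So $\partial_t\phi_t|_{t=0}$ equals
$$T_i\zeta(s)=-\int_{\{\eta_i=s\}}\partial_y\eta_i\,\frac{\zeta_{ab}v_i^av_i^b}{2\kappa_i}\,dx .$$

For smooth functions $U_i$, the functions $\mu_i=U_i(\eta_i)\,\partial_y\eta_i\,|\partial_y\eta_i|$ solve (1). Drop the index $i$ temporarily. Equation (1) gives $\partial_b(\mu v^b/\kappa)=-\theta\mu/\kappa$. Using also $\beta_y=Dw_y+w_y^2$, we find
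$$\partial_a\partial_b\Big(\frac{\mu v^av^b}{\kappa}\Big)=(\theta^2-D\theta)\frac\mu\kappa+\partial_y\Big(\frac{\beta\mu}\kappa\Big)=\frac{\beta\mu_y+\gamma\mu}{\kappa}.$$
Integration by parts therefore gives
$$\sum_i\int U_i\,T_i\zeta\,ds=-\iint\frac{\zeta E}{2\kappa}\,dx\,dy=\iint\zeta\sum_i\big(b_iU_i'(\eta_i)+c_iU_i(\eta_i)\big)\,d\eta_1d\eta_2 .\tag{3}$$
Here $b_i,c_i$ are smooth on the closed box, and $b_i$ vanishes nowhere because $\beta_i\ne0$. In particular,
$$T_1\zeta(s)=\int (c_1\zeta)(s,\eta_2)\,d\eta_2-\frac d{ds}\int (b_1\zeta)(s,\eta_2)\,d\eta_2,$$
and similarly for $T_2$.

*Step 2: dense range.* Let $\chi(s)=\exp(-1/(d^2-s^2))$. We claim that
$$(T_1,T_2):C_c^\infty(J^2)\to C_c^\infty(J)^2$$
has dense range for the norm $\max_i\sup|k_i|/\chi$.

A continuous functional annihilating the range is a pair of distributions $U_1,U_2$ with $\sum_i(b_iU_i'+c_iU_i)=0$. Divide this equation by $b_1$ and integrate against a test function of $\eta_2$ with integral 1. The result is an equation $U_1'+aU_1=b$ with $a,b$ smooth. So $U_1$ is smooth, and likewise $U_2$.

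The associated $\mu_i$ solve (1)–(2), so they vanish by Lemma 1. The Hahn–Banach theorem proves the claim.

*Step 3: positivity up to the edges.* Take $\omega\in C_c^\infty(J)$ with integral 1, and set
$$\zeta_0=\frac{\eta_1\chi(\eta_1)\omega(\eta_2)}{b_1}+\frac{\eta_2\chi(\eta_2)\omega(\eta_1)}{b_2}.$$
Near the ends of $J$ we have $T_i\zeta_0=-s\chi'+O(\chi)\ge\chi$, since $-s\chi'/\chi\to+\infty$. Choose $k_i\in C_c^\infty(J)$ with $T_i\zeta_0+k_i\ge\chi$ on $J$.

Step 2 provides $\zeta_1\in C_c^\infty(J^2)$ with $|T_i\zeta_1-k_i|\le\chi/2$. Then $\zeta=\zeta_0+\zeta_1$ satisfies $T_i\zeta\ge\chi/2$ for $i=1,2$.

*Step 4: the nonlinear error.* The function $\psi=\chi^{3/4}$ is Lipschitz, and every derivative of $\zeta$ is $O(\psi(\eta_1))$. Parametrize the perturbed curves of the first family by $r=\pm\eta_2$. They solve
$$d\eta_1/dr=G(\eta,t\operatorname{Hess}\zeta),$$
where $G$ is smooth and $G(\eta,0)=0$.

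By Gronwall's inequality, the solution starting at $s$ stays within $C|t|\psi(s)$ of $s$. In that range $\psi\le2\psi(s)$ for small $t$. Thus $q=\partial_t\eta_1$, which vanishes at entry, satisfies
$$dq/dr=O(|t|\psi(s))\,q+a(s,r)+O(|t|\psi(s)^2),$$
where $a=O(\psi(s))$ and $\int a\,dr=T_1\zeta(s)$. Hence
$$\partial_t\phi_t(s)=T_1\zeta(s)+O(|t|\chi(s)^{3/2})\ge\chi(s)/4$$
for small $t$, uniformly in $s$. The second family is treated in the same way. ∎

For $f\in\mathcal G$, we can therefore *push* at any nonconstant orbit: to the left for $t>0$, and to the right for $t<0$. We identify $N_{f_t}$ with $N_f$ sheet by sheet over the box. Pushes have two properties.

**(P1)** Take an orbit arc between transversals lying outside the interiors of the flow boxes. Its holonomy $P_t$ satisfies $\partial_tP_t\ge0$, strictly if the arc meets the interior of a flow box. Indeed, $P_t$ is a composition of fixed increasing diffeomorphisms and of maps $\phi_t$, extended by the identity.

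**(P2)** The flow boxes can be chosen to avoid finitely many given points, saddle connections and closed orbits, provided none of these orbits is the chosen orbit or its antipode. Indeed, their projections meet a short projected arc of the chosen orbit in $\{K<0\}$ in finitely many points.

## 4. Proof of Theorem B

A point is *recurrent* if it is neither a zero nor periodic and lies in its own α- and ω-limit sets. A *connection* is an orbit from a saddle to a saddle, possibly the same one.

The *left successor* of a connection is the unstable separatrix of its terminal saddle that is followed by orbits just to its left. Right successors are defined similarly. A *one-sided cycle* is a cyclic sequence of connections in which each is the left successor of the previous one, or each is the right successor.

We use two classical facts about smooth fields with hyperbolic zeros on closed orientable surfaces [NZ, Ch. 2; PM, Ch. 4].

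* Every α- or ω-limit set is a zero, a closed orbit or a one-sided cycle, or else contains a recurrent point (Poincaré–Bendixson, Maier, Cherry).
* Every recurrent point lies on a simple closed transversal.

**Lemma 4 (continuation).** *Let $Y_t$, $t\in[0,1]$, be a continuous family of smooth fields on such a surface. For $t<1$, let $a_t$ be an orbit arc of $Y_t$ depending continuously on $t$. Suppose its initial and final points converge as $t\to1$ to $z$ and $z'$, with $Y_1(z')\ne0$. If the ω-limit set of $z$ under $Y_1$ contains a recurrent point, then $a_t$ converges to an orbit arc of $Y_1$.*

*Proof.* The forward $Y_1$-orbit of $z$ crosses some closed transversal infinitely often. Let $\varpi$ be a closed bump 1-form dual to this transversal, supported in a thin collar, with $\varpi(Y_t)\ge0$ for $t$ near 1.

By homotopy invariance, $\int_{a_t}\varpi$ is bounded. If the durations of the arcs tended to infinity along a sequence $t\to1$, these integrals would also tend to infinity. So the durations are bounded.

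Their limit values form an interval of times at which the orbit of $z$ is at $z'$. Since $Y_1(z')\neq0$, this interval is a single point. ∎

Let $\mathcal U\subset\mathcal G$ be nonempty and open. We will find a Morse–Smale member. Shrink $\mathcal U$ so that the surfaces $N_f$, the zeros and the separatrices are identified continuously over $\mathcal U$.

Call an unstable separatrix *trapped* if it tends to a sink, or meets the interior of a compact transversal segment $I$ that has a return holonomy $P:I\to\operatorname{int}I$. In the second case it tends to a closed orbit, since $P$ is increasing. Trapped stable separatrices are defined by reversing time.

Being trapped is an open condition. Shrink $\mathcal U$ around an immersion with the largest number of trapped separatrices. Then

$(*)$ *the same separatrices are trapped for every $f\in\mathcal U$.*

The arguments below are symmetric under time reversal and under exchange of left and right.

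### Step 1. Three consequences of $(*)$

Let $f\in\mathcal U$.

*(a) A separatrix tending to a closed orbit is trapped.*

Suppose it is unstable and approaches from the left. It meets the interior of a transversal $[0,s_1]$ whose return map satisfies $P(0)=0$ and $P(s_1)<s_1$. After a small left push at the closed orbit, $P_t(0)>0$ and $P_t(s_1)<s_1$. So the separatrix is trapped for $f_t$, and hence for $f$ by $(*)$.

*(b) The successors of a connection are not trapped.*

Suppose the left successor is trapped, and push left at the connection. By (P1), the unstable separatrix that formed the connection now passes just to the left of the terminal saddle. It then follows the successor, arbitrarily closely as $t\downarrow0$. So it becomes trapped, contradicting $(*)$.

*(c) There is no one-sided cycle.*

Suppose there is a left cycle. It has a return map $P$ on a transversal $(0,s_1]$, with $P(0+)=0$.

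If $P$ is the identity, push at the closed orbit through $s_1$, avoiding that point and all connections. The cycle survives, and its return map is no longer the identity. After changing $s_1$ and using the symmetries, we may therefore assume $P(s_1)<s_1$.

Now push left at the connection through $0$. Slide the transversal backwards along the flow so that $0$ precedes all flow boxes on that connection. For small $t>0$, the orbit of $0$ passes strictly to the left of the next saddle. By (P1), it also passes strictly to the left of each later saddle of the cycle.

Hence $P_t$ is defined on $[0,s_1]$, with $P_t(0)>0$ and $P_t(s_1)<s_1$. The unstable separatrix through $0$ has become trapped, contradicting $(*)$.

In particular, throughout $\mathcal U$:

$(**)$ *an untrapped separatrix is either a connection or has a recurrent point in its limit set.*

### Step 2. Separatrices accumulate on recurrent points

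*Let $f\in\mathcal U$, and let $z$ be a recurrent point in a component of $N_f$ that contains a zero. Then $z$ lies in the limit sets of a stable and of an unstable separatrix.*

Let $W$ be the closure of the union of the stable separatrices. Since $z$ lies on no separatrix, it suffices by symmetry to show $z\in W$. Suppose not. Take a closed transversal $C$ through $z$, with first return map $P$. Let $J$ be any component of $C\setminus W$ that meets the orbit of $z$.

We claim that $P$ is defined on all of $J$. Otherwise some $a\in J$ is an endpoint of a component of the domain of $P$, and $a$ never returns to $C$. Consider its ω-limit set.

* It is not a saddle, since $a\notin W$. It is not a cycle, by Step 1(c).
* It is not a sink or a closed orbit, since then nearby points would not return either.
* It contains no recurrent point. Indeed, the monotone map $P$ has a one-sided limit at $a$, so Lemma 4 would show that $a$ returns.

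This exhausts the possibilities and proves the claim.

Since $W$ is invariant, $P$ maps each such component into another. Take the component $J$ containing $z$, and the least $n\geq1$ with $P^n(z)\in J$. Then $P^n(J)\subset J$.

If $J$ is an interval, the successive visits of the orbit of $z$ to $J$ form a strictly monotone sequence. This contradicts recurrence. Hence $J=C$, and $P$ is a homeomorphism of $C$. Its suspension is an entire component of $N_f$ without zeros, again a contradiction.

### Step 3. Removing recurrence

*Choose $f\in\mathcal U$ with the largest number of connections. Then the components of $N_f$ containing zeros have no recurrent points.*

Suppose there is a recurrent orbit in such a component. Push at it, avoiding all connections, so that they persist. Let $I=[-d,d]$ be the exit side of a flow box, with the recurrent orbit passing through $0\in I$. Choose $c,\varepsilon>0$ so that, for $|t|\le\varepsilon$, we have $f_t\in\mathcal U$ and $\partial_t\phi_t\ge c$ wherever $|\phi_t|\le d/2$.

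By Step 2, an unstable and a stable separatrix accumulate at $0$. They are neither trapped nor connections. They cross $I$ at points $s^u,s^s\in(-d/2,d/2)$ with $0<|s^u-s^s|<c\varepsilon$. Assume $s^u<s^s$; in the other case use negative $t$.

As $t$ increases from 0, continue the arcs joining these two points to their saddles. By (P1), $s^u(t)$ increases with speed at least $c$, while $s^s(t)$ does not increase. The points cannot meet, since that would create an additional connection. So they remain in $[s^u,s^s]$.

The continuation cannot stop at any $t_*\le\varepsilon$. Both crossing points converge as $t\uparrow t_*$, by monotonicity. At $t_*$ the two separatrices are untrapped by $(*)$, and are not connections by maximality. By $(**)$, Lemma 4 applies to both arcs, truncated at fixed points near their saddles; for the stable arc we reverse time. So the arcs continue to $t_*$, and beyond it by transversality to $I$.

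We conclude that $s^u(\varepsilon)\ge s^u+c\varepsilon>s^s$, a contradiction.

### Step 4. All separatrices are trapped

For the immersion of Step 3, every untrapped separatrix is a connection, by $(**)$. By Step 1(b), the left successor of a connection is then again a connection. So any connection would lead to a one-sided cycle, contradicting Step 1(c).

Thus all separatrices are trapped, and by $(*)$ this holds throughout $\mathcal U$. No member of $\mathcal U$ has a connection. By Step 2, none has a recurrent point in a component containing zeros.

### Step 5. Components without zeros

Such a component is a torus. Suppose no member of $\mathcal U$ has a closed orbit on it. Then all limit sets on it contain recurrent points.

Push at a recurrent orbit as in Step 3. Take an orbit arc from $0\in I$ to a point $s\in I$ with $|s|<\min(c\varepsilon,d/2)$, say $s<0$. Keep its initial point fixed as $t$ increases. By Lemma 4 the arc continues, and its endpoint moves with speed at least $c$ until it reaches $0$. This produces a closed orbit, a contradiction.

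So some member of $\mathcal U$ has a closed orbit on this torus, with return map satisfying $P(0)=0$. If $P$ is the identity near $0$, push at a neighbouring closed orbit while avoiding the given one. We may thus assume $P(s_1)\neq s_1$ for some small $s_1$.

A small push at the given orbit, in the appropriate direction, now gives $P(s)-s$ opposite signs at $0$ and $s_1$. Hence a closed orbit exists for all nearby immersions. It is essential, since there are no zeros. Its complement is therefore an annulus, which contains no recurrent point.

Treating the tori one at a time, we shrink $\mathcal U$ so that no member has a recurrent point.

### Step 6. Hyperbolicity of closed orbits

Take $f\in\mathcal U$ and consider the parallel surfaces $f_t=f+t\nu$. Their second fundamental forms are $A-t\,d\nu\cdot d\nu$. Up to a positive factor, their symbols are
$$p_t=p-t\,|d\nu(\xi^\perp)|^2 .$$
Thus $\partial_tp_t\le0$, with strict inequality over $\{K<0\}$.

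Let $(x_t(r),\xi_t(r))$ be a smooth family of Hamiltonian trajectories in $\{p_t=0\}$. Differentiate the identities $p_t=0$ and $\xi\cdot\partial_rx=2p_t=0$ in $t$. Hamilton's equations give
$$\partial_r(\xi\cdot\partial_tx)=(\partial_tp_t)(x,\xi).$$
Integrate along an arc that starts at a fixed base point and returns to a fixed transverse curve in $\{K<0\}$. It follows that the return maps near any closed orbit satisfy $\partial_tP_t\neq0$.

So $\{(s,t):P_t(s)=s\}$ is a smooth curve. The critical points of its projection to $t$ are exactly the nonhyperbolic fixed points. Countably many such local families of return maps account for all closed orbits at all small $t$. By Sard's theorem, some $f_t\in\mathcal U$ has only hyperbolic closed orbits.

For this immersion, every limit set is a zero or a closed orbit, and there are no connections. Infinitely many closed orbits would accumulate at a regular point, since each leaves fixed small neighbourhoods of the zeros. That point lies in the open forward or backward basin of a sink, a source or a hyperbolic closed orbit. Such a basin contains at most one closed orbit, so this is impossible.

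Hence $X_{f_t}$ is Morse–Smale. ∎

## 5. An estimate for the linearized problem

Call $h\in C^\infty(T^*\Sigma\setminus0)$ an *escape function* for $f$ if it is real, positively homogeneous of degree 1, and satisfies $H_ph>0$ on $\{p=0\}$. By compactness, the last condition is equivalent to
$$H_ph+C_0\,p^2|\xi|^{-2}\ge c|\xi|^2\tag{4}$$
for some $C_0,c>0$. So the set $\mathcal C\subset\mathrm{Imm}^\infty$ of immersions with an escape function is open.

We use **Giroux's theorem** [Gi; Ge, §4.8]: *if a closed oriented surface in a cooriented contact 3-manifold has Morse–Smale characteristic foliation, then some contact vector field is transverse to it.*

The contact fields on $S^*\Sigma$ are the projections of the fields $H_h$ with $h$ homogeneous of degree 1. Transversality to $N_f$ means $H_ph\ne0$ on $\{p=0\}$. Using cutoffs, we can choose the sign separately on each component of $N_f$. Theorem B therefore shows that **$\mathcal C$ is open and dense**.

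### A second-order equation

Let $m\in\mathrm{Imm}^3$, $V\in C^3$ and $e=e_m(V)$. In this subsection all geometric quantities belong to $m$. Put
$$B_{ij}=\nu\cdot\nabla_i\nabla_jV,\qquad S_{ijk}=\nabla_ie_{jk}+\nabla_je_{ik}-\nabla_ke_{ij}.$$
Then $B$ is the first variation of $A$ along $m+tV$. Differentiating the definition of $e$, and linearizing the Gauss equation, gives
$$\nabla_i\nabla_jV=B_{ij}\nu+g^{kl}\big(S_{ijk}-A_{ij}\,V_k\cdot\nu\big)m_l,\tag{5}$$
$$\hat A^{ij}B_{ij}=\operatorname{div}\operatorname{div}e-\Delta\operatorname{tr}e+K\operatorname{tr}e .\tag{6}$$
These identities extend from smooth data to $C^3$ data by approximation. Define
$$L_mV=\nabla_i(\hat A^{ij}V_j)+2Kg^{kl}\big((V_k\cdot\nu)\,m_l-(V_k\cdot m_l)\,\nu\big).$$
By (5), (6) and $\operatorname{div}\hat A=0$,
$$L_mV=(\operatorname{div}\operatorname{div}e-\Delta\operatorname{tr}e-K\operatorname{tr}e)\,\nu+\hat A^{ij}g^{kl}S_{ijk}\,m_l .\tag{7}$$

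The principal symbol of $L_m$ is the scalar $-p$. Its first term is symmetric, and the coefficient matrices in its second term are skew. Hence, for smooth $m$, the operator $L_m-L_m^*$ has order zero.

Write $\|\cdot\|_s$ for the $H^s$ norm.

**Lemma 5.** *Let $f\in\mathcal C$. There is a constant $C$ such that, for all $m$ sufficiently $C^3$-close to $f$ and all $V\in C^3$,*
$$\|V\|_1\le C\big(\|e_m(V)\|_2+\|V\|_0\big).\tag{8}$$

*Proof.* Use the Hermitian $L^2$ product of $g_f$, and write $L=L_f$. Let $\tilde L_m$ be $L_m$ multiplied by the ratio of the area forms of $m$ and $f$. Let $Q$ be a scalar, formally self-adjoint, classical pseudodifferential operator with principal symbol $h$. Set
$$\mathfrak q_m(V)=-2\operatorname{Im}\langle\tilde L_mV,QV\rangle .$$
Then $\mathfrak q_f$ is the quadratic form of $i(QL-L^*Q)$, whose principal symbol is $H_ph$. By (4) and Gårding's inequality,
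$$c\|V\|_1^2\le\mathfrak q_f(V)+C\|LV\|_{-1}^2+C\|V\|_0^2.\tag{9}$$

We show that (9) is stable under $C^3$ perturbation. Using a fixed finite spanning family of smooth vector fields $Z_a$, write
$$\tilde L_m-L=\sum Z_a^*s_{ab}Z_b+\sum M_aZ_a .$$
Here $s_{ab}=s_{ba}$ are real scalar functions. The quantity $\delta=\sum\|s_{ab}\|_{C^1}+\sum\|M_a\|_{C^0}$ tends to zero as $m\to f$ in $C^3$.

Clearly $\|(\tilde L_m-L)V\|_{-1}\le C\delta\|V\|_1$. Since $[Z_a,Q]$ has order 1 and $s_{ab}$ is symmetric,
$$|\mathfrak q_m(V)-\mathfrak q_f(V)|\le\Big|\sum\langle[Q,s_{ab}]Z_bV,Z_aV\rangle\Big|+C\delta\|V\|_1^2\le C\delta\|V\|_1^2 .$$
The last step is Calderón's commutator estimate: $\|[Q,s]\|_{L^2\to L^2}\le C\|s\|_{C^1}$ for $Q$ of order 1 [Ca, CM].

For small $\delta$ we can absorb these errors, so (9) holds with $\mathfrak q_m$ and $\tilde L_m$ in place of $\mathfrak q_f$ and $L$. Finally, $|\mathfrak q_m(V)|\le C\|L_mV\|_0\|V\|_1$, and $\|L_mV\|_0\le C\|e_m(V)\|_2$ by (7). This gives (8). ∎

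**Lemma 6.** *If $f\in\mathcal C$, $V\in H^1$ and $e_f(V)=0$, then $V$ is smooth.*

*Proof.* By (7), $LV=0$ in distributions. We show that, for each integer $k\ge1$, $V\in H^{(k+1)/2}$ implies $V\in H^{(k+2)/2}$. For $\tau\in[0,1]$ put
$$\ell=(h^2+\epsilon^2|\xi|^2)^{1/2},\qquad \rho_\tau=\Big(\frac{\ell}{1+\tau\ell}\Big)^k .$$
Then $H_p(h\rho_\tau)=\rho_\tau a_\tau$, where
$$a_\tau=H_ph+\frac{k}{1+\tau\ell}\cdot\frac{h^2H_ph+\epsilon^2h|\xi|\,H_p|\xi|}{\ell^2}.$$
Since $\epsilon|h||\xi|\le\ell^2/2$, on $\{p=0\}$ we have
$$a_\tau\ge H_ph-\tfrac{k\epsilon}2\big|H_p|\xi|\big|.$$
Fix $\epsilon$ so that the right side is positive there. The factor $(1+\tau\ell)^{-1}$ lies in $[0,1]$. By compactness,
$$r_\tau:=a_\tau+C_1p^2|\xi|^{-2}\ge c|\xi|^2$$
for some $C_1,c>0$ independent of $\tau$.

Let $Q_\tau,R_\tau,G_\tau$ be quantizations of $h\rho_\tau$, $\rho_\tau|\xi|^{-2}$ and $(\rho_\tau r_\tau)^{1/2}$, cut off near $\xi=0$. These families are bounded in orders $k+1$, $k-2$ and $1+k/2$ respectively. The symbol calculus gives
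$$i(Q_\tau L-L^*Q_\tau)+C_1L^*R_\tau L=G_\tau^*G_\tau+E_\tau,$$
with $E_\tau$ bounded in order $k+1$.

For fixed $\tau>0$, the operators $Q_\tau$ and $G_\tau$ have order 1, and $R_\tau$ has order $-2$. Mollifications $V_n$ of $V$ converge to $V$ in $H^{(k+1)/2}$, and $LV_n\to0$ in $L^2$ by Friedrichs' lemma. Evaluate the quadratic forms of both sides on $V_n$ and let $n\to\infty$. This gives
$$\|G_\tau V\|_0^2\le C\|V\|_{(k+1)/2}^2,$$
uniformly in $\tau$. Letting $\tau\to0$ shows that $G_0V\in L^2$. Since $G_0$ is elliptic of order $1+k/2$, the claim follows. ∎

## 6. Removing the kernel

For $f\in\mathcal C$, let $\mathcal K_f=\{V\in H^1:e_f(V)=0\}$. By Lemmas 5 and 6 and Rellich's theorem, this is a finite-dimensional space of smooth maps. It contains the six-dimensional space $\mathcal T_f$ of trivial bendings.

Suppose $f_n\to f$ in $\mathcal C$. By (8), $L^2$-orthonormal families in $\mathcal K_{f_n}$ have subsequences converging, weakly in $H^1$ and strongly in $L^2$, to orthonormal families in $\mathcal K_f$. So $\dim\mathcal K_f$ is upper semicontinuous, and
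$$\mathcal R=\{f\in\mathcal C:\mathcal K_f=\mathcal T_f\}$$
is open. We prove density by adapting the argument of [AH, §6].

**Proposition 7.** *The set $\mathcal R$ is dense in $\mathrm{Imm}^\infty$.*

*Proof.* In any nonempty open subset of $\mathcal C$, the immersions minimizing $\dim\mathcal K_f$ form a nonempty open set. By Lemma 2, this set contains an $f$ that satisfies (G) and has no straight asymptotic arc in $\{K<0\}$. We show that every $V\in\mathcal K_f$ is trivial.

The metric of $f+tV$ is constant to first order. The linearized Codazzi equation and (6) therefore give
$$\operatorname{div}\hat B=0,\qquad \hat B^{ij}A_{ij}=0.$$
Hence we have the Green identity
$$\int_\Sigma\hat B^{ij}f_i\cdot W_j=-\int_\Sigma\hat B^{ij}A_{ij}\,\nu\cdot W=0\qquad\text{for all }W\in H^1.\tag{10}$$

Let $\varphi:\Sigma\to\mathbb R^3$ be smooth. The dimension of $\mathcal K_{f+t\varphi}$ is constant for small $t$. By the compactness above, there are nonzero $t_n\to0$ and $W^n\in\mathcal K_{f+t_n\varphi}$ with $W^n\to V$ weakly in $H^1$. By (10),
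$$0=\int\hat B^{ij}(f+t_n\varphi)_i\cdot W^n_j=t_n\int\hat B^{ij}\varphi_i\cdot W^n_j .$$
Divide by $t_n$, pass to the limit, and use (5):
$$0=\int\hat B^{ij}\varphi_i\cdot V_j=-\int\varphi\cdot\hat B^{ij}\nabla_i\nabla_jV=-2\int(\varphi\cdot\nu)\det B .$$
Since $\varphi$ is arbitrary, $\det B\equiv0$.

Suppose $B\neq0$ somewhere. On a small open set, $\hat B=\pm v\otimes v$ for a smooth nonvanishing vector field $v$. The two equations for $\hat B$ become
$$A(v,v)=0,\qquad \nabla_vv=-(\operatorname{div}v)\,v .$$
So $K\le0$ on this set, and the integral curves of $v$ are both asymptotic and geodesic. They are therefore straight segments. Since $\{K=0\}$ has empty interior, some of them meet $\{K<0\}$. This contradicts the choice of $f$, so $B=0$.

Since $e_f(V)=0$, there is a unique smooth $a:\Sigma\to\mathbb R^3$ with $V_i=a\times f_i$. Differentiating gives
$$\nabla_j\nabla_iV=a_j\times f_i+A_{ij}\,a\times\nu .$$
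With $B=0$, equation (5) reads $\nabla_j\nabla_iV=A_{ij}\,a\times\nu$. So $a_j\times f_i=0$ for all $i,j$. Thus $a$ is constant and $V$ is trivial. ∎

## 7. Proof of Theorem A

Let $f\in\mathcal R$. We claim that there are an open $C^3$ ball $\mathcal O_f$ about $f$ and a constant $C$ such that
$$\|V\|_1\le C\|e_m(V)\|_2\tag{11}$$
whenever $m\in\mathcal O_f$ and $V\in C^3$ is $L^2$-orthogonal to $\mathcal T_m$.

Otherwise there are $m_n\to f$ in $C^3$ and $V_n\perp\mathcal T_{m_n}$ with $\|V_n\|_1=1$ and $\|e_{m_n}(V_n)\|_2\to0$. By (8), $\|V_n\|_0$ is bounded away from zero. A weak $H^1$ limit is then a nonzero element of $\mathcal K_f$ orthogonal to $\mathcal T_f$, which is impossible. This proves (11), and assertion 1 follows.

For assertion 2, let $f_1,f_2\in\mathcal O_f$ and put $m=(f_1+f_2)/2\in\mathcal O_f$. We have the exact identity
$$2e_m(f_1-f_2)=g_{f_1}-g_{f_2}.$$
Decompose $f_1-f_2=2\Omega m+b+V$, where $\Omega$ is a constant skew matrix, $b$ is a constant vector and $V\perp\mathcal T_m$. By (11), $\|V\|_1\le C\|g_{f_1}-g_{f_2}\|_2$. Rearranging the decomposition gives
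$$f_1=(I-\Omega)^{-1}(I+\Omega)f_2+(I-\Omega)^{-1}b+(I-\Omega)^{-1}V .$$
The matrix $(I-\Omega)^{-1}(I+\Omega)$ is a rotation, and $\|(I-\Omega)^{-1}\|\le1$. Assertion 2 follows.

For assertion 3, let $f_s$ be a continuous path in $\mathrm{Imm}^3$ with constant induced metric and $f_0\in\mathcal O_f$. The set of $s$ for which $f_s$ is congruent to $f_0$ is closed. It is also open: if $\rho\circ f_s=f_0$, then $\rho\circ f_{s'}\in\mathcal O_f$ for $s'$ near $s$, and assertion 2 applies. So every $f_s$ is congruent to $f_0$.

Finally, $\bigcup_{f\in\mathcal R}\mathcal O_f$ is open in $\mathrm{Imm}^3$ and contains $\mathcal R$. It therefore meets each $\mathrm{Imm}^k$, $3\le k\le\infty$, in an open dense set that contains no flexible immersion. ∎

## References

[Al] A. D. Alexandrov, On a class of closed surfaces, *Mat. Sbornik* 4 (1938).

[AH] Z. An, L.-H. Huang, Static vacuum extensions with prescribed Bartnik boundary data near a general static vacuum metric, *Ann. PDE* 10 (2024).

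[An] M. T. Anderson, Local rigidity of surfaces in space forms, arXiv:0709.3202.

[Ca] A. P. Calderón, Commutators of singular integral operators, *Proc. Nat. Acad. Sci. USA* 53 (1965).

[CdV] Y. Colin de Verdière, Spectral theory of pseudodifferential operators of degree 0 and an application to forced linear waves, *Anal. PDE* 13 (2020).

[CM] R. Coifman, Y. Meyer, *Au delà des opérateurs pseudo-différentiels*, Astérisque 57 (1978).

[Co] R. Connelly, A counterexample to the rigidity conjecture for polyhedra, *Publ. Math. IHÉS* 47 (1977).

[CS] Y. Colin de Verdière, L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, *Comm. Pure Appl. Math.* 73 (2020).

[CV] S. Cohn-Vossen, Unstarre geschlossene Flächen, *Math. Ann.* 102 (1930).

[Fo] A. Fogelsanger, *The generic rigidity of minimal cycles*, thesis, Cornell University, 1988.

[Ge] H. Geiges, *An Introduction to Contact Topology*, Cambridge University Press, 2008.

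[GGS] R. Garcia, C. Gutierrez, J. Sotomayor, Structural stability of asymptotic lines on surfaces immersed in ℝ³, *Bull. Sci. Math.* 123 (1999).

[Gi] E. Giroux, Convexité en topologie de contact, *Comment. Math. Helv.* 66 (1991).

[Gl] H. Gluck, Almost all simply connected closed surfaces are rigid, Lecture Notes in Math. 438 (1975), 225–239.

[GQRZ] M. Ghomi, H. Qiu, M. Raffaelli, Y. Zhang, Nonrigidity of smooth tight surfaces, arXiv:2611.17269.

[Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[HK] Q. Han, M. Khuri, Rigidity in the class of orientable compact surfaces of minimal total absolute curvature, arXiv:1104.0474.

[Ni] L. Nirenberg, Rigidity of a class of closed surfaces, in *Nonlinear Problems*, University of Wisconsin Press, 1963.

[NZ] I. Nikolaev, E. Zhuzhoma, *Flows on 2-dimensional Manifolds*, Lecture Notes in Math. 1705 (1999).

[Pe] M. M. Peixoto, Structural stability on two-dimensional manifolds, *Topology* 1 (1962).

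[PM] J. Palis, W. de Melo, *Geometric Theory of Dynamical Systems*, Springer, 1982.

[Sp] M. Spivak, *A Comprehensive Introduction to Differential Geometry*, Vol. V, Publish or Perish.

[ST] R. Sa Earp, E. Toubiana, Discrete and nondiscrete isometric deformations of surfaces in ℝ³, *Siberian Math. J.* 43 (2002).
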